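\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\ep}{\epsilon}
\newcommand{\bk}{\bar{\kappa}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\begin{document}

\title[Dynamical Exponents for Disordered Pinning]{Dynamical Critical Exponents for Polymer Pinning With Quenched Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat-bath dynamics of a random walk polymer above a wall carrying a frozen i.i.d.\ Gaussian potential. The polymer starts flat against the wall, and $\rho(t)$ is its density of contacts at time $t$. Without disorder, $\rho(t)$ decays with exponent $3/4$ below the critical point and $1/4$ at the critical point. We find the decay exponent for every disorder strength and every mean potential. It is $3/4$ up to the annealed critical point, it decreases continuously and strictly between the annealed and quenched critical points, and at the quenched critical point it equals $1/2$. Thus arbitrarily weak disorder changes a dynamical critical exponent, and the annealed critical point is a transition point of the quenched dynamics. We also show that the relaxation and mixing times of a polymer of length $N$ are $N^{2+o(1)}$, up to and including the quenched critical point. For a general excursion law $n^{-c}\varphi(n)$ whose two critical points differ, we show that the heat-bath dynamics on the set of contacts has dynamical exponent $1$ at the annealed critical point and exactly $c$ at the quenched one.
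\end{abstract}

\maketitle

\section{Introduction}
In a pinning model a polymer collects a reward wherever it touches a wall, and its equilibrium behavior is governed by the set of contacts. Without the reward, the distances between successive contacts are i.i.d.\ with law
\begin{equation}\label{law}
 p_n=\frac{\varphi(n)}{n^c},\qquad n\geq 1,\qquad \sum_n p_n=1,
\end{equation}
where $c>1$ and $\varphi>0$ is slowly varying. In the basic example $p_n$ is the probability that simple random walk first returns to $0$ at time $2n$, and then $p_n\sim n^{-3/2}/(2\sqrt{\pi})$. A contact at $n$ receives the weight
\[
 w_n=e^{\beta(u+V_n)},\qquad u=-\frac{\beta}{2}+\Delta,
\]
where $\beta>0$ and $(V_n)_{n\in\ZZ}$ is an i.i.d.\ standard Gaussian sequence with law $P^V$. For integers $a<b$ the partition function is
\begin{equation}\label{Zdef}
 Z(a,b)=\sum_{k\geq1}\ \sum_{a=n_0<\dots<n_k=b}\ \prod_{i=1}^k p_{n_i-n_{i-1}}w_{n_i}.
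\end{equation}
We set $Z(a,a)=1$ and $Z_n=Z(0,n)$. The Gibbs measure $\pi_{a,b}$ gives the contact set $A=\{n_1,\dots,n_{k-1}\}$ a probability proportional to its term in \eqref{Zdef}.

The quenched free energy $F(\Delta)=\lim n^{-1}\log Z_n$ exists a.s.\ and in $L^1$, and is nonrandom and continuous; see \cite{Gi07}. It vanishes for $\Delta\leq\Delta_c$ and is positive for $\Delta>\Delta_c$, where $\Delta_c=\Delta_c(\beta)\geq0$ is the \emph{quenched critical point}. Since $E^Vw_n=e^{\beta\Delta}$, the \emph{annealed critical point} is $\Delta=0$. For $c<3/2$ and small $\beta$ the two coincide \cite{Al08}. They differ for large $\beta$ \cite{To08}, and for all $\beta$ when $c>3/2$ \cite{AZ09}, \cite{DGLT09}; the order of the gap for $3/2<c<2$ was found by Alexander and Zygouras \cite{AZ09}. Simple random walk was the subject of conflicting predictions \cite{FLNO88}, \cite{DHV92}. It was left open in \cite{AZ09} and settled by Giacomin, Lacoin and Toninelli \cite{GLT10} (see also \cite{BL18}):
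\begin{equation}\label{gap}
 \Delta_c(\beta)>0\quad\text{for all }\beta>0,\text{ when }(p_n)\text{ is the simple random walk law.}
\end{equation}

These results locate the transition. One would also like to know which critical exponents replace the homogeneous ones, and what distinguishes the interval $(0,\Delta_c]$, on which the free energy is zero, from the rest of the depinned phase. Here we answer both questions for the motion of the polymer.

Consider paths $\eta:\ZZ\to\{0,1,2,\dots\}$ with $|\eta_{i+1}-\eta_i|=1$ and $\eta_i\equiv i\pmod 2$. We call $n$ a contact if $\eta_{2n}=0$. On paths over $[2a,2b]$ which vanish at both ends, let
\[
 \mu_{a,b}(\eta)\ \propto\prod_{a<n<b:\ \eta_{2n}=0}2w_n .
\]
Under $\mu_{a,b}$ the contact set has law $\pi_{a,b}$, with the simple random walk law $(p_n)$, and given the contacts the excursions are independent and uniform. In the \emph{path dynamics} each $\eta_i$ is resampled at rate $1$ from its conditional law given its neighbors. Explicitly, nothing happens unless $\eta_{i-1}=\eta_{i+1}=y\geq1$. In that case $\eta_i$ becomes $y-1$ or $y+1$, with equal probabilities if $y\geq2$, and with odds $2w_{i/2}:1$ if $y=1$. We write $\Trel(N)$ and $\Tmix(N)$ for the relaxation time (inverse spectral gap) and total variation mixing time of this chain for $\mu_{0,N}$.

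On the whole line, let $\eta(t)$ be the process started from the \emph{flat} path, in which every $n$ is a contact, and let $\PP$ be its law for fixed disorder. By the ergodic theorem, for almost every disorder the contacts at time $t$ have the nonrandom density
\[
 \rho(t)=E^V\,\PP(\eta_0(t)=0).
\]

For constant weights this dynamics is well studied. Caputo, Martinelli and Toninelli \cite{CMT08} proved that $\Tmix(N)=O(N^2\log N)$ for every value of the weight, and further results appear in \cite{DFF02}, \cite{CLMST12}, \cite{La14}, \cite{Ya21}. Those works all concern homogeneous weights, and we know of no published counterpart for random ones.

The role of the disorder can be described heuristically through the rare ``rich'' segments of the Imry--Ma strategy. Define
\begin{equation}\label{kappa}
 \kappa=\kappa(\beta,\Delta)=\sup\{s\geq0:\ E^VZ_n^s\leq1\text{ for all }n\},\qquad \bk=\min(\kappa,1).
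\end{equation}
Short segments with partition function at least $\Lambda$ then have density about $\Lambda^{-\kappa}$. Suppose that by time $t$ the polymer has equilibrated over distances $\ell=t^{1/2}$. Touching the wall in the middle of such a stretch costs a factor $\ell^{-3/2}=t^{-3/4}$, so a segment of weight $\Lambda$ is visited with probability about $\min(1,\Lambda t^{-3/4})$. Averaging over $\Lambda$ suggests the decay $t^{-3\bk/4}$. To justify this one must show that the disorder creates no barriers which delay equilibration, even at the critical point, and one must find $\kappa$ there.

Our main result is as follows.

\begin{theorem}\label{thm}
Consider the path dynamics, with any $\beta>0$.

(i) For $\Delta\leq\Delta_c$,
\[
 \lim_{t\to\infty}\frac{\log\rho(t)}{\log t}=-\zeta(\Delta),\qquad\text{where }\ \zeta=\frac34\,\bk .
\]
The exponent $\zeta$ equals $3/4$ for $\Delta\leq0$. It is continuous and strictly decreasing on $[0,\Delta_c]$, it has a corner at $\Delta=0$, and
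\[
 \zeta(\Delta_c)=\frac12 .
\]
For $\Delta>\Delta_c$ we have $\inf_t\rho(t)>0$.

(ii) For $\Delta\leq\Delta_c$, in $P^V$-probability,
\[
 \Trel(N)=N^{2+o(1)},\qquad \Tmix(N)=N^{2+o(1)},\qquad \PP(\eta_0(t)=0)=t^{-3/4+o(1)}.
\]

(iii) By contrast, for constant weights $w_n\equiv w>0$ we have $\rho(t)=t^{-3/4+o(1)}$ if $w<1$, and $\rho(t)=t^{-1/4+o(1)}$ at the critical point $w=1$.
\end{theorem}

So arbitrarily weak disorder changes the critical decay exponent from $1/4$ to $1/2$. In the marginal case disputed in \cite{FLNO88} and \cite{DHV92}, this exhibits the relevance of disorder through an exactly determined exponent, and not only through a shift of the critical point. Moreover both critical points can be read off from the relaxation of a single infinite sample. Part (ii) shows that the anomalous decay comes from rare sites, and it extends the diffusive bound of \cite{CMT08} to the depinned and critical disordered model, up to a factor $N^{o(1)}$. Part (iii) is a simple consequence of \cite{CMT08} and is included for comparison.

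For a general law \eqref{law} there is a natural dynamics on the contact set itself. In the \emph{contact dynamics}, the status of each $x\in\{1,\dots,N-1\}$ is resampled at rate $1$ from its conditional law under $\pi_{0,N}$. This is the heat-bath version of a reversible nearest particle system; such systems in random environments were introduced by Chen and Liggett \cite{CL92}. We denote its relaxation time by $\Trel^*(N)$.

\begin{theorem}\label{thm2}
Suppose \eqref{law} holds with $c>1$, and $\Delta_c(\beta)>0$. Then for $0\leq\Delta\leq\Delta_c$,
\[
 \Trel^*(N)=N^{z+o(1)}\quad\text{in $P^V$-probability, where }z=1/\kappa.
\]
The dynamical exponent $z$ is continuous, convex and strictly increasing on $[0,\Delta_c]$, with $z(0)=1$ and $z(\Delta_c)=c$.
\end{theorem}

Continuously varying power laws caused by rare regions are familiar in the physics of disordered particle systems \cite{No86}. A critical dynamical exponent equal to the decay exponent of the interaction was predicted for long-range quantum Ising chains by Juh\'asz, Kov\'acs and Igl\'oi \cite{JKI14}, and Theorem \ref{thm2} is an analog of that prediction. The equilibrium identity $\kappa(\Delta_c)=1/c$, which we need as a tool, is suggested by the strong-disorder renormalization picture of \cite{TC01}, \cite{DR14}. It parallels the determination of the critical moment for directed polymers by Junk and Lacoin \cite{JL24}. Our proof of it uses the rare-stretch argument of \cite{BG04}, \cite{GT06} and the finite-size criterion of \cite{DGLT09}.

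We do not determine the subpolynomial corrections in these theorems, or the relaxation time in the pinned phase. Theorem \ref{thm2} also leaves open the case in which the two critical points coincide.

\section{Notation and idea of the proof.}
{\bf Idea of the proof.}
The first step concerns equilibrium. We show that for $\Delta\leq\Delta_c$ a polymer of length $N$ makes only $N^{o(1)}$ contacts, and that $E^VZ_n^s\leq n^{-cs+o(1)}$ for $s<\bk$. The reason is that each contact is a place where a rich segment could be inserted. By the definition of $\kappa$, such an insertion leaves the $\kappa$th moment nearly unchanged, since the gain offsets the rarity. If there were polynomially many places to choose from, the entropy of the choice would push the $\kappa$th moment above $1$. For this we need $\kappa\leq1$, which is where the gap between the critical points is used.

The second step is a Poincar\'e inequality. We remove contacts one at a time, from right to left. The congestion of this scheme is measured by a quantity $W$ which is typically at most $N^{c+o(1)}$. In the path dynamics, removing a contact also requires a long excursion to readjust, and we show that this costs only an additional factor $N^{1/2}$. For $c=3/2$ the total is $N^{2+o(1)}$, so the richest segments are just unable to slow the diffusive relaxation.

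The last step uses monotonicity. To bound the contact density from above, we hold the polymer down at the points of a grid and release the grid in stages. For the lower bound, we compare with an equilibrium polymer whose ends are held at a height slightly above $t^{1/4}$.

{\bf Notation.}
The letter $C$ denotes constants which may change from line to line and may depend on fixed parameters, but not on $n$, $N$, $t$ or the disorder. For deterministic $a_N$, the bound $a_N\leq N^{\gamma+o(1)}$ means that $a_N\leq C_\ep N^{\gamma+\ep}$ for every $\ep>0$. Regular variation gives $p_n=n^{-c+o(1)}$ and
\begin{equation}\label{regvar}
 p_{n'}\leq Cp_n\quad(n'\geq n),\qquad\quad \frac{p_np_{n'}}{p_{n+n'}}\leq Cp_{\min(n,n')}.
\end{equation}
The variable $Z(a,b)$ depends only on the weights in $(a,b]$, the ratio $Z(a,b)/w_b$ is independent of $w_b$, and $Z(a,b)\geq Z(a,x)Z(x,b)$ for $a\leq x\leq b$. By Jensen's inequality and continuity, $E^VZ_n^s\leq1$ for all $s\leq\kappa$. Also $\kappa<\infty$, since $w_1$ is unbounded.

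For a heat-bath chain with equilibrium $\mu$, the Dirichlet form is $\mD(f)=\sum_i\mu(\Var_if)$, where $\Var_i$ is the conditional variance given all coordinates except the $i$th. The relaxation time is $\sup_f\Var_\mu f/\mD(f)$. If the chain starts from $\mu(\cdot\mid B)$, then its total variation distance from $\mu$ at time $t$ is at most
\begin{equation}\label{L2}
 \mu(B)^{-1/2}e^{-t/\Trel}.
\end{equation}
See \cite{LP17} for these and other standard facts about reversible chains.

We run all versions of the path dynamics with the same clocks and the same uniform variables, choosing the lower height when the uniform variable is small. This coupling preserves the pointwise order of paths. Raising the initial path or the boundary values raises the process. Increasing the weights, or holding contacts fixed at height $0$, lowers it. We allow weights equal to $0$. An interval $I=[a,b]$ of contact indices corresponds to the path over $[2a,2b]$, and $|I|=b-a$.

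\begin{definition}
For $I=[a,b]$ and $a\leq x<b$, let
\[
 R_x=\frac{Z(x,b)}{w_bp_{b-x}}=\frac{1}{\pi_{x,b}(A=\emptyset)},\qquad W_I=\sum_{a<x<b}(1+w_x)R_x .
\]
We call $I$ \emph{$m$-regular} if $\pi_{x,b}(e^{|A|/m})\leq4$ for all $a\leq x<b$. In that case $\pi_{a,b}(|A|)\leq2m$.
\end{definition}

\section{Rich Segments}
In this section $(p_n)$ is any law satisfying \eqref{law}.

\begin{lemma}\label{rich}
Let $s>\kappa$. For all large $\Lambda$ there is a positive integer $r\leq C\log\Lambda$ with $P^V(Z_r\geq\Lambda)\geq\Lambda^{-s}$.
\end{lemma}

\begin{proof}
Take $s'\in(\kappa,s)$ and $n$ with $E^VZ_n^{s'}>1$. Tilt the law of $X=\log Z_n$ by $e^{s'X}$, and let $g$ be the tilted mean. The relative entropy of the tilt is $h=s'g-\log E^Ve^{s'X}$, so $0\leq h<s'g$. Choose $\ep>0$ with $h+\ep<s'(g-\ep)$. By Cram\'er's theorem, for large $j$ a sum of $j$ independent copies of $X$ exceeds $j(g-\ep)$ with probability at least $e^{-j(h+\ep)}$. Now $\log Z_{jn}$ dominates such a sum, so we may take $r=jn$ with $j=\lceil\log\Lambda/(g-\ep)\rceil$.
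\end{proof}

\begin{lemma}\label{convex}
On $(-\infty,\Delta_c]$ the function $z=1/\kappa$ is convex, nondecreasing, continuous and at most $c$. If $\Delta_c>0$, then $z(0)=1$, the right derivative of $z$ at $0$ is positive, and $z$ is strictly increasing on $[0,\Delta_c]$.
\end{lemma}

\begin{proof}
Suppose $\kappa<1/c$. Choose $s>\kappa$ and $c'>c$ with $c's<1$, and let $\Lambda$ and $r$ be as in Lemma \ref{rich}. Divide the positive integers into blocks $\{x,\dots,x+r\}$, and call a block rich if $w_x\geq1$ and $Z(x,x+r)\geq\Lambda$. Blocks are rich independently, with probability $q\geq\Lambda^{-s}/C$. Consider the configurations which jump directly from the end of each rich block to the start of the next. We have $\log p_n\geq-c'\log n-C$. By Jensen's inequality, the mean contribution of one jump and one rich block to the logarithm of the partition function is therefore at least
\[
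 \log\Lambda-c'\log\frac{r+1}{q}-C .
\]
This is positive for large $\Lambda$, so $F>0$ by the law of large numbers. Hence $z\leq c$ for $\Delta\leq\Delta_c$.

Writing $\|Y\|_s=(E^VY^s)^{1/s}$, we have $z(\Delta)\leq y$ if and only if $\|Z_n\|_{1/y}\leq1$ for all $n$. Since $Z_n$ is increasing and log-convex in $\Delta$, H\"older's inequality shows that $z$ is nondecreasing and convex. The sets $\{z\leq y\}$ are closed, so $z$ is also continuous at the endpoint $\Delta_c$.

At $\Delta=0$ we have $E^VZ_n\leq1$, while for $\Delta>0$ the annealed partition function grows exponentially. Thus $z(0)\leq1<z(\Delta)$ for $\Delta>0$. If $\Delta_c>0$, continuity gives $z(0)=1$. Finally, when $\Delta$ is so negative that $\|w_1\|_2\leq1$, Minkowski's inequality gives $\|Z_n\|_2\leq1$ and hence $z\leq1/2$. The remaining assertions follow by convexity.
\end{proof}

The bound $E^VZ_n^s\leq1$ shows that the next sum is at most $N$. The insertion of rich segments gives much more.

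\begin{lemma}\label{insert}
Let $\Delta\leq\Delta_c$ and $0<s<\kappa$. Then
\[
 \sum_{n=1}^NE^VZ_n^s\leq N^{1-s/\kappa+o(1)}.
\]
\end{lemma}

\begin{proof}
Fix $K$ with $(K\kappa-1)(1-s/\kappa)\geq1$, and fix $\ep>0$ and an integer $j\geq1$. Let $\Lambda=N^K$. By Lemma \ref{rich} and Markov's inequality, for large $N$ there is $r\leq C\log N$ such that $q=P^V(Z_r\geq\Lambda)$ satisfies
\[
 \Lambda^{-\kappa-\ep}\leq q\leq\Lambda^{-\kappa}.
\]
Call $x$ a \emph{marker} if $Z(x,x+r)\geq\Lambda$. Let $G(a,b)$ be the event that no marker $x$ has $(x,x+r]\subset(a,b]$, and set
\[
 \sigma=\sum_{n=1}^NE^V\big[Z_n^\kappa;\,G(0,n)\big].
\]

For $\mathbf n=(n_1,\dots,n_j)\in\{1,\dots,N\}^j$ define $y_0=0$, $x_i=y_{i-1}+n_i$ and $y_i=x_i+r$. Let $B_{\mathbf n}$ be the event that for every $i\leq j$, the event $G(y_{i-1},x_i)$ occurs and $x_i$ is a marker. On $B_{\mathbf n}$ we have $Z_{y_j}\geq\Lambda^j\prod_iZ(y_{i-1},x_i)$. The intervals $(y_{i-1},x_i]$ and $(x_i,y_i]$ are all disjoint, so by independence
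\begin{equation}\label{ins1}
 \sum_{\mathbf n}E^V\big[Z_{y_j}^\kappa;\,B_{\mathbf n}\big]\geq(\Lambda^\kappa q\sigma)^j\geq(\Lambda^{-\ep}\sigma)^j .
\end{equation}
On $B_{\mathbf n}$, every marker in $[0,y_j-r]$ is at distance less than $r$ from some $x_i$, so there are at most $2rj$ such markers. Since $\mathbf n$ is determined by $(x_1,\dots,x_j)$, for given disorder and a given value $M$ of $y_j$ at most $(2rj)^j$ of the events $B_{\mathbf n}$ occur. The left side of \eqref{ins1} is therefore at most
\[
 (2rj)^j\sum_{M\leq j(N+r)}E^VZ_M^\kappa\leq(2rj)^j\,j(N+r).
\]
It follows that $\sigma\leq CN^{K\ep+1/j}\log N$. We apply H\"older's inequality on $G(0,n)$ and on its complement, which has probability at most $N\Lambda^{-\kappa}$, to obtain
\[
 \sum_{n=1}^NE^VZ_n^s\leq N^{1-s/\kappa}\sigma^{s/\kappa}+N(N\Lambda^{-\kappa})^{1-s/\kappa}.
\]
The last term is at most $1$ by the choice of $K$. Since $\ep$ and $j$ are arbitrary, the lemma follows.
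\end{proof}

Let $S_N(a)=\sum_{n=0}^NZ(a,a+n)$, and let $S_N^m(a)$ be the part of this sum coming from terms of \eqref{Zdef} with at least $m$ excursions. We omit $a$ when it is $0$.

\begin{proposition}\label{moments}
Suppose $\Delta_c>0$, $\Delta\leq\Delta_c$ and $0<s<\bk$. Then

(i) $E^VS_N^{\,s}\leq N^{o(1)}$;

(ii) for all $\delta,B>0$ and all $m\geq N^\delta$, $E^V(S_N^m)^s\leq CN^{-B}$;

(iii) $E^VZ_n^s\leq n^{-cs+o(1)}$.
\end{proposition}

\begin{proof}
The left sides increase with $\Delta$, and $\bk=1$ for $\Delta\leq0$. We may thus assume $\Delta\geq0$, so that $\kappa\leq1$. For $s'\in(s,\kappa)$, subadditivity of $y\mapsto y^{s'}$ and Lemma \ref{insert} bound the $s'$th moment of $S_N$ by $N^{1-s'/\kappa+o(1)}$. Jensen's inequality and $s'\uparrow\kappa$ give (i).

A configuration with at least $m$ excursions can be cut at contacts into $j$ pieces in at least $\binom{m-1}{j-1}$ ways. Hence
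\[
 \binom{m-1}{j-1}S_N^m\leq\sum_{1\leq n_1,\dots,n_j\leq N}\ \prod_{i=1}^jZ(n_1+\dots+n_{i-1},\,n_1+\dots+n_i).
\]
For fixed $j$, subadditivity, independence and Lemma \ref{insert} give
\[
 E^V(S_N^m)^{s'}\leq N^{-\delta s'(j-1)+j(1-s'/\kappa)+o(1)}.
\]
Choose $s'$ so that $1-s'/\kappa<\delta s'/2$, and then take $j$ large. This proves (ii).

For (iii), fix $0<\delta<1$ and let $m=\lceil n^\delta\rceil$. A term of $Z_n$ with fewer than $m$ excursions has an excursion from some $a$ to some $b$ with $b-a>n/m$. Then $a\leq g<b$ for some multiple $g$ of $\lfloor n/m\rfloor$ in $[0,n)$, and there are at most $Cm$ such multiples. Therefore
\[
 Z_n\leq S_n^m+\Big(\max_{l\geq n/m}p_l\Big)\sum_g S_g\sum_{g<b\leq n}w_bZ(b,n).
\]
The inner sum is independent of $S_g$, and by reflection it has the law of $w_0S_{n-g-1}$. By (i) and (ii),
\[
 E^VZ_n^s\leq n^{\delta-cs(1-\delta)+o(1)},
\]
and $\delta$ is arbitrary.
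\end{proof}

\begin{proposition}\label{critical}
If $\Delta_c>0$, then $\kappa(\Delta_c)=1/c$.
\end{proposition}

\begin{proof}
By Lemma \ref{convex}, $1/c\leq\kappa(\Delta_c)<1$. Suppose there is an $s$ with $1/c<s<\kappa(\Delta_c)$, and write $M_n=E^VZ_n^s$. As in \cite{DGLT09}, for $n\geq k$ we decompose according to the last contact in $[0,n-k]$ and the contact following it:
\[
 Z_n=\sum_{l=k}^nZ_{n-l}\sum_{i=0}^{k-1}p_{l-i}\,w_{n-i}Z(n-i,n).
\]
It follows that $M_n\leq\theta_k\max_{n'\leq n-k}M_{n'}$, where
\[
 \theta_k=E^V(w_1^s)\sum_{i=0}^{k-1}M_i\sum_{l\geq k}p_{l-i}^s .
\]
At $\Delta=\Delta_c$, Proposition \ref{moments}(iii) gives
\[
 \theta_k\leq k^{o(1)}\sum_{i=0}^{k-1}(1+i)^{-cs}(k-i)^{1-cs}\leq k^{1-cs+o(1)}.
\]
So $\theta_k<1$ for some $k$. By continuity this remains true for some $\Delta>\Delta_c$. For that $\Delta$ the sequence $M_n$ is bounded, so $F(\Delta)=0$ by Jensen's inequality, which is a contradiction.
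\end{proof}

We now collect the estimates needed for the dynamics. Given $\delta>0$ and $t\geq1$, put $m=\lceil t^\delta\rceil$. Let $\mG_t$ be the event that for all integers $0\leq a<b\leq t$,
\[
 w_b\geq t^{-1},\qquad Z(a,b)\leq t^{5c},\qquad [a,b]\text{ is $m$-regular}.
\]

\begin{lemma}\label{inputs}
Suppose $\Delta_c>0$, $\Delta\leq\Delta_c$ and $0<s<\bk$. Then $P^V(\mG_t^c)\leq t^{-2}$ for large $t$. Further, for $I=[a,b]$ and $a\leq x<b$,
\begin{equation}\label{Wmom}
 E^VR_x^s\leq|I|^{o(1)},\qquad E^VW_I^s\leq|I|^{1+o(1)},
\end{equation}
and uniformly in $N/4\leq n\leq3N/4$,
\begin{equation}\label{middle}
 E^V\pi_{0,N}(n\in A)\leq E^V\big[\pi_{0,N}(n\in A)^s\big]\leq N^{-cs+o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Proposition \ref{moments}(iii) gives \eqref{Wmom}. It also gives \eqref{middle}, because
\[
 \pi_{0,N}(n\in A)\leq\frac{Z(0,n)Z(n,N)}{w_Np_N}.
\]

The first two conditions in $\mG_t$ fail with probability $O(t^{-3})$, by the Gaussian tail and the bound $E^VZ_n^{1/c}\leq1$. By Proposition \ref{moments}(ii), off another event of probability $O(t^{-3})$ we have $S^m_{\lfloor t\rfloor}(a)\leq t^{-c-3}$ for all $0\leq a\leq t$. A term of $Z(x,b)$ whose number of excursions lies in $[jm,(j+1)m)$, with $j\geq1$, can be cut into $j$ pieces having at least $m$ excursions each. Such terms therefore total at most $t^{-(c+3)j}$. Since $Z(x,b)\geq w_bp_{b-x}\geq t^{-c-2}$ for large $t$, we get
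\[
 \pi_{x,b}(e^{|A|/m})\leq e+t^{c+2}\sum_{j\geq1}e^{j+1}t^{-(c+3)j}\leq4. \qedhere
\]
\end{proof}

\section{Relaxation in a Finite Interval}
In this section the weights are fixed, $I=[0,N]$, and we write $\pi=\pi_{0,N}$ and $\mu=\mu_{0,N}$. The first lemma is a weighted canonical path bound, valid for any law \eqref{law}.

\begin{lemma}\label{tree}
If $I$ is $m$-regular, then for every function $\Phi$ of the contact set,
\[
 \Var_\pi\Phi\leq8m\sum_{0<x<N}R_x\sum_{A\subset(0,x)}\pi(A\cup\{x\})\big(\Phi(A\cup\{x\})-\Phi(A)\big)^2 .
\]
\end{lemma}

\begin{proof}
For a contact set $B$ with $n$ elements, let $B_i$ consist of its $i$ smallest elements. Since $\sum_{j\geq0}e^{-j/m}\leq2m$, the Cauchy--Schwarz inequality gives
\[
 \big(\Phi(B)-\Phi(\emptyset)\big)^2\leq2m\sum_{i=1}^ne^{(n-i)/m}\big(\Phi(B_i)-\Phi(B_{i-1})\big)^2 .
\]
We average over $B$. For $A\subset(0,x)$, the sum of $\pi(B)e^{|B\cap(x,N)|/m}$ over all $B$ with $B\cap(0,x]=A\cup\{x\}$ equals $\pi(A\cup\{x\})R_x$ times an expectation under $\pi_{x,N}$, and by regularity this expectation is at most $4$.
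\end{proof}

For the rest of the section $(p_n)$ is the simple random walk law. The next lemma is Wilson's argument \cite{Wi04}, as adapted to a wall in \cite{CMT08}.

\begin{lemma}\label{wilson}
Consider the path dynamics on $l$ steps, with arbitrary fixed boundary heights and all weights $0$, so that the equilibrium is uniform on paths which are strictly positive in the interior. Its relaxation time is at most $l^2/2$, and from any start its distance from equilibrium at time $t$ is at most $l^3e^{-2t/l^2}$.
\end{lemma}

\begin{proof}
We may assume there are at least two paths. The drift of $\eta_i$ is
\[
 \tfrac12(\eta_{i-1}+\eta_{i+1})-\eta_i+\mathbf 1\{\eta_{i-1}=\eta_{i+1}=1\},
\]
and the indicator is a decreasing function of the path. So for the coupled processes $\eta\geq\eta'$ started from the highest and lowest paths, $D=\sum_i\sin(\pi i/l)(\eta_i-\eta_i')$ has drift at most $-(1-\cos(\pi/l))D\leq-2D/l^2$. Initially $D\leq l^2$, and $D\geq1/l$ unless the two processes agree. This bounds the coupling time, and both assertions follow.
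\end{proof}

We next estimate the cost of bringing an excursion down to the wall at one point. Let $\nu$ be the uniform measure on strictly positive excursions of $2n$ steps, and let $\mD_\nu$ be the Dirichlet form of its heat-bath dynamics. For $0<x<n$ let
\[
 E_x=\{\eta_{2x-1}=\eta_{2x+1}=1\}.
\]
On $E_x$ necessarily $\eta_{2x}=2$, and lowering this height to $0$ identifies $E_x$ with the set of pairs of excursions of $2x$ and $2(n-x)$ steps. There are $4^np_n/2$ excursions of $2n$ steps, so
\begin{equation}\label{nuE}
 \nu(E_x)=\frac{p_xp_{n-x}}{2p_n}\asymp\min(x,n-x)^{-3/2}.
\end{equation}

\begin{lemma}\label{trace}
With $r=\min(x,n-x)$, for every $f$,
\[
 \big(\nu(f\mid E_x)-\nu(f)\big)^2\leq C\,r^{3/2}n^{1/2}\,\mD_\nu(f).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $r=x$. Let $g=\mathbf 1_{E_x}/\nu(E_x)$. For $l\geq0$ let $f_l$ and $g_l$ be the conditional expectations of $f$ and $g$ given the heights outside the open interval $(2x-2l,2x+2l)$. Norms are in $L^2(\nu)$. We claim that
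\begin{equation}\label{gl}
 \|g_l-1\|^2\leq C\Big(\frac{x}{\max(l,1)}\Big)^{3/2}.
\end{equation}

For $l=0$ this follows from \eqref{nuE}. Suppose $1\leq l\leq x$. The event $E_x$ is decreasing, so its conditional probability is largest when both boundary heights are $0$, and then it is $O(l^{-3/2})$ by \eqref{nuE}. Thus $g_l\leq C(x/l)^{3/2}$, which implies \eqref{gl} because $g_l$ has mean $1$. In particular $g_x\leq C$, and hence $g_l\leq C$ for all $l\geq x$. This covers $x<l\leq4x$.

Now suppose $l>4x$, and let $M=2x+2l$. If $M\geq2n$ then $g_l=1$, so assume $M<2n$. Let $X$ be simple random walk from $0$. By the ballot theorem, the probability that $X$ stays positive up to time $k$ and ends at $y>0$ is
\begin{equation}\label{ballot}
 \psi_k(y)=\frac yk\,P(X_k=y).
\end{equation}
We have $\nu(\eta_M=y)=2\psi_M(y)\psi_{2n-M}(y)/p_n$. The same formula for the second of the two excursions shows that $g_l$ is the following function of $y=\eta_M$:
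\[
 g_l=\frac{\psi_{M-2x}(y)}{\psi_M(y)}\cdot\frac{p_n}{p_{n-x}}.
\]
Direct computation gives, for $y\leq k$,
\[
 \frac{\psi_{k-2}(y)}{\psi_k(y)}=\frac{k^2-y^2}{(k-1)(k-2)},\qquad\frac{p_k}{p_{k-1}}=1-\frac{3}{2k}.
\]
Multiplying $x$ such factors, we see that $\psi_{M-2x}(y)/\psi_M(y)$ lies between $1-4xy^2/M^2$ and $1+Cx/M$, and that $p_n/p_{n-x}$ lies between $1-3x/n$ and $1$. (If $y>M-2x$ the first ratio is $0$, and its lower bound is nonpositive.) Hence
\[
 |g_l-1|\leq C\,\frac xM\Big(1+\frac{\eta_M^2}{M}\Big).
\]
For $M\leq n$ the bound $\psi_{2n-M}(y)\leq Cyn^{-3/2}$ gives $\nu(\eta_M^4)\leq CE(X_M^6)/M\leq CM^2$. For $M>n$ the same conclusion follows by symmetry. So $\|g_l-1\|^2\leq C(x/l)^2$, and \eqref{gl} is proved.

Let $l_0=0$ and $l_i=2^{i-1}$ for $i\geq1$, stopping at the first index with $l_i\geq n$, for which $g_{l_i}=1$. By orthogonality,
\[
 \nu(f\mid E_x)-\nu(f)=\sum_{i\geq1}\nu\big[(g_{l_{i-1}}-g_{l_i})(f-f_{l_i})\big].
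\]
Lemma \ref{wilson} gives $\|f-f_l\|^2\leq8l^2\mD_\nu(f)$. With \eqref{gl}, the absolute value of the sum is at most
\[
 C\sum_{i\geq1}(x/l_i)^{3/4}\,l_i\,\mD_\nu(f)^{1/2}\leq Cx^{3/4}n^{1/4}\mD_\nu(f)^{1/2}. \qedhere
\]
\end{proof}

\begin{proposition}\label{poincare}
If $I=[0,N]$ is $m$-regular, the relaxation time of the path dynamics in $I$ is at most
\[
 C\big(N^2+mN^{1/2}W_I\big).
\]
\end{proposition}

\begin{proof}
Let $\Phi(A)=\mu(f\mid A)$, and let $\mD_A$ be the Dirichlet form of the heat-bath dynamics for $\mu(\cdot\mid A)$. Its moves are moves of the full dynamics, with the same rates, so $\sum_A\pi(A)\mD_A(f)\leq\mD(f)$. Given $A$ the excursions are independent, so Lemma \ref{wilson} and tensorization give
\[
 \Var_\mu f\leq2N^2\mD(f)+\Var_\pi\Phi .
\]

Let $A\subset(0,x)$, $a=\max(A\cup\{0\})$ and $r=\min(x-a,N-x)$. For a path with a contact at $x$, let $\nabla_xf$ be the change in $f$ when $\eta_{2x}$ is raised from $0$ to $2$. This move carries $\mu(\cdot\mid A\cup\{x\})$ to $\mu(\cdot\mid A,\ \eta_{2x-1}=\eta_{2x+1}=1)$. Applying Lemma \ref{trace} to the last excursion, and averaging over the others, we obtain
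\[
 \big(\Phi(A\cup\{x\})-\Phi(A)\big)^2\leq2\mu\big((\nabla_xf)^2\mid A\cup\{x\}\big)+Cr^{3/2}N^{1/2}\mD_A(f).
\]
We insert this into Lemma \ref{tree}. Site $2x$ contributes at least $\mu((\nabla_xf)^2;\,\eta_{2x}=0)/(1+2w_x)$ to $\mD(f)$, so the first terms total at most
\[
 Cm\max_x(1+w_x)R_x\;\mD(f).
\]
By \eqref{regvar} we have $\pi(A\cup\{x\})\leq Cw_xr^{-3/2}\pi(A)$, so the second terms total at most
\[
 CmN^{1/2}\sum_xw_xR_x\sum_A\pi(A)\mD_A(f).
\]
Both totals are at most $CmN^{1/2}W_I\mD(f)$.
\end{proof}

\section{Leaving the Wall}
Until the proof of Theorem \ref{thm2} we consider the path dynamics, so that $c=3/2$ and, by \eqref{gap}, $\Delta_c>0$. Fix $0<\delta<1/20$, and let $m=\lceil t^\delta\rceil$ and $J=\lceil1/\delta\rceil$.

The flat path has exponentially small equilibrium probability, so a direct use of \eqref{L2} would lose a factor of the length. We avoid this by releasing the contacts in stages. Given an interval $I$ with $|I|\leq t$, split it into $\min(m,|I|)$ intervals whose integer lengths differ by at most $1$, and repeat with each piece. After $J$ generations all pieces have length $1$. We call the collection of all these intervals, including $I$, the \emph{hierarchy} of $I$.

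\begin{lemma}\label{stages}
Let $t$ be large, suppose $\mG_t$ occurs, and let $I=[a,b]\subset[0,t]$. Suppose every interval in the hierarchy of $I$ has relaxation time at most $t^{1-3\delta}$. Then there is a process which lies below the path dynamics in $I$ started from the flat path, and whose law at time $t$ is within $e^{-t^\delta}$ of $\mu_{a,b}$ in total variation.
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $J$ equal periods. During the $i$th period, hold the endpoints of the intervals of generation $J-i$ at height $0$. The flat path is the product of the equilibria of generation $J$.

Suppose that an interval $I'$ of generation $J-i$ starts period $i$ from the product of the equilibria of its children. This product is the equilibrium of $I'$ conditioned on at most $m$ prescribed contacts. On $\mG_t$ each child has partition function at least $t^{-3}$, and $I'$ has partition function at most $t^{8}$, so the conditioning event has probability at least $t^{-Cm}$. By \eqref{L2}, at the end of the period the law in $I'$ is within $t^{Cm}\exp(-t^{3\delta}/J)$ of equilibrium. Adding these errors over at most $Jt$ intervals proves the lemma.
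\end{proof}

\begin{proposition}\label{upper}
Let $\Delta\leq\Delta_c$. Then $\rho(t)\leq t^{-3\bk/4+o(1)}$. Further, for each $\ep>0$ we have $\PP(\eta_0(t)=0)\leq t^{-3/4+\ep}$ with $P^V$-probability tending to $1$.
\end{proposition}

\begin{proof}
Fix $0<s<\bk$, and let $L$ be the largest power of $m$ not exceeding $t^{1/2-4\delta}$. Then $L\geq t^{1/2-5\delta}/2$. Call an interval $I$ in the hierarchy of $[0,L]$ \emph{heavy} if $W_I>t^{3/4-3\delta}$, and \emph{good} if its own hierarchy contains no heavy interval. Intervals of length $1$ are good. On $\mG_t$, by Proposition \ref{poincare}, an interval which is not heavy has relaxation time at most
\[
 C\big(L^2+mL^{1/2}t^{3/4-3\delta}\big)\leq t^{1-3\delta}.
\]
The dynamics in an interval with its ends held at $0$ lies below $\eta$. So Lemma \ref{stages} shows that on $\mG_t$, for every good $[a,b]$ and every $a\leq n\leq b$,
\begin{equation}\label{goodbound}
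 \PP(\eta_{2n}(t)=0)\leq\pi_{a,b}(n\in A\cup\{a,b\})+e^{-t^\delta}.
\end{equation}

Let $Y$ be the number of heavy intervals. By \eqref{Wmom} and Markov's inequality, applied to each generation,
\begin{equation}\label{EY}
 E^VY\leq L\,t^{-s(3/4-3\delta)+o(1)}.
\end{equation}
At most $(J+1)Y$ intervals fail to be good. So if $[0,L]$ is not good, it is covered by at most $m(J+1)Y$ maximal good intervals. By regularity, each of these has at most $2m+2$ expected contacts in equilibrium, counting its endpoints. Thus, whether or not $[0,L]$ is good, on $\mG_t$ we have
\[
 \sum_{n}\PP(\eta_{2n}(t)=0)\leq\sum_{n}\pi_{0,L}(n\in A)+Cm^2Y+CLe^{-t^\delta},
\]
where both sums run over $L/4\leq n\leq3L/4$. Each term on the left has mean $\rho(t)$. By Lemma \ref{inputs} and \eqref{EY},
\[
 \rho(t)\leq L^{-3s/2+o(1)}+t^{2\delta-s(3/4-3\delta)+o(1)}+Ct^{-2}.
\]
Letting $\delta\downarrow0$ and $s\uparrow\bk$ proves the first assertion.

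Since $\bk\geq2/3$, for each $\delta$ we can choose $s$ so that the right side of \eqref{EY} tends to $0$. Then $[0,L]$ is good with probability tending to $1$. By \eqref{middle}, for $n=\lfloor L/2\rfloor$ we also have $\pi_{0,L}(n\in A)\leq L^{-3/2+\delta}$ with probability tending to $1$. The second assertion follows from \eqref{goodbound} and stationarity, as $\delta$ is arbitrary.
\end{proof}

We turn to lower bounds. Let $H$ be the least multiple of $4$ exceeding $t^{1/4+\delta}$, and let $\ell=H^2$. The height estimate in the next proof is of the kind obtained in \cite{DFF02}.

\begin{lemma}\label{above}
Let $0\leq w_n'\leq w_n$ be arbitrary, and let $\mu'$ be the Gibbs measure with weights $w_n'$ on paths over $[-2\ell,2\ell]$ with both boundary heights $H$. For large $t$, uniformly in the weights and in $B\subset(-\ell,\ell)$,
\[
 \PP\big(\eta(t)\text{ has a contact in }B\big)\geq\mu'(\text{there is a contact in }B)-e^{-t^\delta}.
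\]
\end{lemma}

\begin{proof}
The stationary process for $\mu'$ starts above the flat path, and it stays above $\eta$ as long as $\eta_{\pm2\ell}\leq H$. So it suffices to show that $\eta_{\pm2\ell}\leq H$ throughout $[0,t]$, off an event of probability $e^{-t^\delta}$.

Information travels only along chains of successive clock rings at neighboring sites. Hence, at the cost of an event of probability $e^{-t}$, we may replace $\eta$ by the process over $[-2N,2N]$ with fixed ends, where $N=\lceil t^2\rceil$. On this interval let $\xi$ be the dynamics with no wall, in which the two choices are always equally likely, started from the flat path raised by $H/2$. As long as $\xi\geq2$ everywhere, $\xi$ obeys the same update rule as $\eta$, so $\xi\geq\eta$.

The drift of $\xi_i$ is $\frac12(\xi_{i-1}+\xi_{i+1})-\xi_i$. Let $q_v$ be the transition kernel of rate-one simple random walk absorbed at the ends, and let $M_j$ be the martingale part of $\xi_j$. Then
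\[
 \xi_i(t')=\sum_jq_{t'}(i,j)\xi_j(0)+\sum_{|j|<2N}\int_0^{t'}q_{t'-v}(i,j)\,dM_j(v).
\]
The first sum lies in $[H/2,H/2+1]$. The second is the final value of a martingale with jumps at most $2$ and with predictable quadratic variation at most $C\int_0^{t'}(1+v)^{-1/2}dv\leq C\sqrt t$, for $t'\leq t$. By Bernstein's inequality for martingales, it exceeds $H/8$ in absolute value with probability at most $2\exp(-t^{2\delta}/C)$. Also, a given height changes by more than $H/8$ during a given unit of time with probability at most $e^{-H/C}$. A union bound over sites and integer times shows that $2\leq\xi\leq H$ everywhere up to time $t$, off an event of probability $\frac12e^{-t^\delta}$.
\end{proof}

\begin{proposition}\label{lower}
For large $t$, any weights, and $0\leq r\leq\ell/2$,
\begin{equation}\label{lowerbd}
 \sum_{n=0}^r\PP(\eta_{2n}(t)=0)\geq\frac1C\min\big(1,\ \ell^{-3/2}w_0Z_r\big)-e^{-t^\delta}.
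\end{equation}
Consequently $\rho(t)\geq t^{-3\bk/4-o(1)}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{above} with $B=\{0,\dots,r\}$, keeping the weights in $B$ and setting the others to $0$. Give each path a further factor $2^{-4\ell}$. The paths with no contact then have total weight at most $P(X_{4\ell}=0)\leq C\ell^{-1/2}$. The paths with first contact $0$ and last contact $r$ have total weight
\[
 2\psi_{2\ell}(H)\,w_0Z_r\,\psi_{2\ell-2r}(H)\geq\frac{w_0Z_r}{C\ell^2},
\]
by \eqref{ballot} and the local limit theorem. This proves \eqref{lowerbd}.

Taking $r=0$ and averaging gives $\rho(t)\geq\ell^{-3/2}/C$. For $s>\kappa$, taking $r$ from Lemma \ref{rich} with $\Lambda=\ell^{3/2}$ gives $\rho(t)\geq\ell^{-3s/2}/(C\log\ell)$. Since $\ell\sim t^{1/2+2\delta}$, the last assertion follows on letting $\delta\downarrow0$ and $s\downarrow\kappa$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm}.}]
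(i) The value of the limit is given by Propositions \ref{upper} and \ref{lower}. The properties of $\zeta$ follow from Lemma \ref{convex} and Proposition \ref{critical}, with $c=3/2$.

Let $\Delta>\Delta_c$. The dynamics in $[0,N]$ started from the flat path lies below its stationary version, so at any time it has at least $\pi_{0,N}(|A|)$ expected contacts. Convexity of $\log Z_N$ in $\Delta$ gives
\[
 \log Z_N(\Delta)-\log Z_N(\Delta_c)\leq\beta(\Delta-\Delta_c)\big(\pi_{0,N}(|A|)+1\big).
\]
We average over the disorder, divide by $N$, and let $N\to\infty$ with $t$ fixed, so that the influence of the boundary disappears. This yields $\rho(t)\geq F(\Delta)/(\beta(\Delta-\Delta_c))>0$ for all $t$.

(ii) The estimate for $\PP(\eta_0(t)=0)$ follows from Proposition \ref{upper} and from \eqref{lowerbd} with $r=0$.

For the upper bounds on $\Trel$ and $\Tmix$, fix $\ep>0$, put $t=N^{2+\ep}$, and take $\delta$ with $4\delta(2+\ep)<\ep/2$. Choose $s<\bk$ with $s(3+\ep)/2>1$. By Lemma \ref{inputs}, with probability tending to $1$ the event $\mG_t$ occurs and $W_I\leq N^{(3+\ep)/2}$ for every $I$ in the hierarchy of $[0,N]$. By Proposition \ref{poincare}, all these intervals then have relaxation time at most $t^{1-3\delta}$. In particular $\Trel(N)\leq t$.

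Lemma \ref{stages} now provides a process which lies below the dynamics from every initial path, and is within $e^{-t^\delta}$ of $\mu_{0,N}$ at time $t$. To obtain a process lying above, start from the highest path and set all weights to $0$ until time $t/2$. By Lemma \ref{wilson}, at time $t/2$ this process is within $8N^3\exp(-N^\ep/4)$ of $\mu_{0,N}(\cdot\mid A=\emptyset)$. On $\mG_t$ we have $\pi_{0,N}(A=\emptyset)\geq t^{-C}$. By \eqref{L2}, its distance from $\mu_{0,N}$ at time $t$ is therefore smaller than any power of $N$. Since areas are at most $N^2$, the expected area between the upper and lower processes at time $t$ tends to $0$. Hence they agree with probability tending to $1$, and $\Tmix(N)\leq t$.

For the lower bounds, let $f$ be the area under the path, so that $\mD(f)\leq2N$. On $\mG_N$ we have $|A|\leq4\lceil N^\delta\rceil$ with $\pi_{0,N}$-probability at least $1/2$, and in that case some excursion has length at least $N^{1-\delta}/C$. By the invariance principle for excursions \cite{Ka76}, the area of a uniform excursion of large length $n$ has variance at least $n^3/C$. Conditioning on $A$ gives $\Var f\geq N^{3-3\delta}/C$. Thus $\Trel(N)\geq N^{2-3\delta}/C$, and $\Tmix\geq\Trel\log2$.

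(iii) Let $N=\lfloor t^{1/2-\delta}\rfloor$. By the bound $\Tmix=O(N^2\log N)$ of \cite{CMT08}, the dynamics in $[-N,N]$ is within $e^{-t^\delta}$ of equilibrium at time $t$, and it lies below $\eta$. The equilibrium probability of a contact at $0$ is $Z_N^2/Z_{2N}$. This is of order $N^{-3/2}$ for $w<1$ and of order $N^{-1/2}$ for $w=1$; see \cite[Chapter 2]{Gi07}. The upper bounds follow. For $w<1$ the lower bound is \eqref{lowerbd} with $r=0$. For $w=1$ we use Lemma \ref{above} with $w_n'\equiv1$ and $B=\{0\}$. Then $\mu'$ is the law of reflected simple random walk conditioned to start and end at height $H=\sqrt\ell$, so by the local limit theorem it has a contact at $0$ with probability at least $\ell^{-1/2}/C$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}.}]
The properties of $z$ are in Lemma \ref{convex} and Proposition \ref{critical}. In particular $\bk=\kappa$ on $[0,\Delta_c]$. With $\pi=\pi_{0,N}$, the Dirichlet form of the contact dynamics is
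\[
 \mD^*(\Phi)=\sum_x\sum_{A\not\ni x}\frac{\pi(A)\pi(A\cup\{x\})}{\pi(A)+\pi(A\cup\{x\})}\big(\Phi(A\cup\{x\})-\Phi(A)\big)^2 .
\]
By \eqref{regvar}, $\pi(A\cup\{x\})\leq Cw_x\pi(A)$. So on $\mG_N$, Lemma \ref{tree} gives $\Trel^*(N)\leq CN^\delta W_{[0,N]}$. By \eqref{Wmom}, for every $\ep>0$ we have $W_{[0,N]}\leq N^{1/\kappa+\ep}$ with probability tending to $1$. This proves the upper bound.

For the lower bound take $s>\kappa$, $0<\ep<1$ and $\Lambda=N^{(1-\ep)/s}$, and let $r\leq C\log N$ be as in Lemma \ref{rich}. By independence of disjoint blocks, with probability tending to $1$ there is a block $B=\{x,\dots,x+r\}\subset(0,N)$ with $w_x\geq1$ and $Z(x,x+r)\geq\Lambda$. With probability tending to $1$ we also have $\max_{n\leq N}w_n\leq N^\ep$ and, by \eqref{Wmom}, $\pi(A=\emptyset)=1/R_0\geq N^{-\ep}$.

Let $\Phi$ be the indicator of the event $A\cap B\neq\emptyset$. Then
\[
 \mD^*(\Phi)\leq\pi(|A\cap B|=1),\qquad\Var_\pi\Phi\geq N^{-\ep}\pi(\Phi=1).
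\]
Condition on the contacts outside $B$, and let $a<x$ and $b>x+r$ be the nearest ones, counting $0$ and $N$. By \eqref{regvar}, the configurations with exactly one contact in $B$ have total weight at most $C(r+1)N^\ep p_{x-a}\,p_{b-x-r}$. Those with at least one contact have total weight at least $\Lambda\,p_{x-a}\,p_{b-x-r}$. Therefore
\[
 \Trel^*(N)\geq\frac{\Var_\pi\Phi}{\mD^*(\Phi)}\geq\frac{N^{(1-\ep)/s-2\ep}}{C\log N}.
\]
Letting $\ep\downarrow0$ and $s\downarrow\kappa$ completes the proof.
\end{proof}

\end{document}
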